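# Gaussian Designs Are the Hardest Subgaussian Designs for Linear Feature Learning

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a multi-index model, the response depends on the covariates $X\in\mathbb R^d$ through a few linear features. The number of labels needed to learn it in polynomial time is understood for Gaussian covariates. We show that Gaussian covariates are the worst case among all subgaussian ones. Let $k^*$ be the largest generative exponent of the link over Gaussian inputs. For every unknown subgaussian design, every choice of features and every fixed accuracy, $\tilde O(d^{\max(1,k^*/2)})$ labels and polynomially many unlabelled points suffice in polynomial time. In particular, polynomial and convex links need only $\tilde O(d)$ labels. Low-degree lower bounds indicate that the exponent is optimal, that the unlabelled points are needed, and that the result fails for subexponential designs. The proof rests on a regularity theorem: every low-dimensional marginal of a subgaussian vector is nearly Gaussian conditionally on a bounded partition, taken from a list that can be computed in polynomial time without labels.

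## 1 Introduction

Nonparametric regression in dimension $d$ requires exponentially many observations unless the regression function has some structure. The multi-index model supplies such structure by assuming that only a few linear features $P^\top X$ matter. About $d$ observations then contain enough information for prediction. The difficulty is computational, since the search for $P$ is not convex.

Follain and Bach [18] looked for a computable estimator that exploits the hidden features, assumes little about the covariates beyond subgaussian tails, and does not know their distribution. Their risk bound for RegFeaL is exponential in $d$, and they leave the curse of dimensionality open. Behind their work lies a basic question: how many labels does an efficient method need when the covariates are only subgaussian? We answer it, up to logarithmic factors, at any fixed accuracy and when unlabelled points are available.

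**Related work.** Inverse regression [22] needs a linearity condition on the design, while local averaging [26] suffers from the ambient dimension. Convex neural networks adapt to the hidden features, but no efficient training algorithm is known for them [1].

For Gaussian designs the theory is sharp. Polynomial links need $\tilde O(d)$ samples [8]. General links need $d^{\max(1,k/2)}$, where $k$ is the generative exponent [10] or the generative leap [9]; see also [15]. Other distributions are left as future work in [9]. Extensions cover spherically symmetric designs [6, 21] and perturbations of the Gaussian [6].

For larger classes of designs, the known exponents are degrees of polynomial approximation. This is the case for subgaussian designs in [7] and for log-concave designs in Diakonikolas, Kane and Ma [16]. The closest work is the Gaussian partitioning of Diakonikolas, Iakovidis, Kane and Ma [14]. They cut the space into cells on which the design has nearly Gaussian moments, assuming that it is smooth with respect to a Gaussian measure. The results of [14, 16] tolerate adversarial labels and depend better on the accuracy than ours, but they do not reach the Gaussian exponent.

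It is classical that most marginals of a high-dimensional vector are close to Gaussian scale mixtures [12, 11]. We need a statement about every marginal. Our starting point is van Handel's convex comparison theorem [24], in the stronger form that Hua, Song and Tudose [20] used to solve Talagrand's convexity problem. Subgaussian comparison was first used algorithmically, to our knowledge, in [13]. We also borrow energy increments [19], nets for images of density matrices [4], and the Cauchy–Schwarz treatment of odd tensors [3]. Bounds of the type of Lemma 2.3 appear in work on log-concave measures [16, 2].

**Contributions.** Our main result, Theorem 4.2, states that every subgaussian design admits a polynomial-time estimator using $\tilde O(d^{\max(1,k^*/2)})$ labels, for every $P$. The exponent $k^*$ involves only the link and Gaussian inputs in the feature space. The design need not have a density, independent coordinates, any symmetry, or an invertible covariance. If the features are bounded, $O(\log d)$ labels suffice for every continuous link.

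The theorem follows from two results about arbitrary subgaussian vectors. Theorem 2.1 gives a Stein identity with a bounded kernel, up to remainders of low complexity. Theorem 4.1 turns it into an algorithmic regularity theorem.

Proposition 4.1 shows, for low-degree tests, that a Gaussian design attains the exponent. It also shows that neither the unlabelled data nor subgaussianity can be dropped.

**Paper organisation.** Section 2 sets up the problem and proves the Stein identity. Section 3 constructs the estimator. Section 4 contains its analysis and the lower bounds, and Section 5 discusses limitations. Auxiliary proofs are in Appendix A.

**Notations.** We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\|\cdot\|_p$ for the $L^p$ norm. Throughout, $d\ge2$, and the constants $c,C>0$ never depend on $d$, on $P$, or on the design except through $\sigma$. The notation $\tilde O$ hides such constants and powers of $\log d$. The Hermite tensors are defined by $e^{v^\top x-|v|^2/2}=\sum_l\langle H_l(x),v^{\otimes l}\rangle/l!$. For a finite partition $\mathcal B$ of $\mathbb R^d$, conditioning on $\mathcal B$ means conditioning on the cell of $X$. We compute with real numbers and solve convex programs to inverse-polynomial accuracy; all inequalities below leave room for this error.

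## 2 Preliminaries

### 2.1 Problem description

We observe independent copies of a pair $(X,Y)$, and further independent copies of $X$ alone.

**Assumption 2.1 (Design).** The vector $X\in\mathbb R^d$ is $\sigma$-subgaussian: $\mathbb E\exp((v^\top X)^2/\sigma^2)\le2$ for every unit vector $v$.

**Assumption 2.2 (Multi-index model).** Given $X$, the response $Y$ has law $\pi(P^\top X,\cdot)$, where $P\in\mathbb R^{d\times s}$ and $\|P\|_F\le1$. The link $\pi$ is a weakly continuous Markov kernel from $\mathbb R^s$ to $\mathbb R$, and $\int y^2\pi(z,dy)$ grows at most polynomially in $z$.

The bound on $P$ is a normalisation: orthonormal features satisfy it after $X$ is multiplied by $\sqrt s$. The function $g(z)=\int y\,\pi(z,dy)$ is continuous with polynomial growth. We want a predictor $f$ with small excess risk $\mathbb E(f(X)-g(P^\top X))^2$. We do not try to recover $P$, which these assumptions do not identify.

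**Definition 2.1 (Gaussian exponent).** The exponent $k^*(\pi)$ is the least $k\ge1$ with the following property, or $\infty$ if there is none. Let $Z$ be any Gaussian vector in $\mathbb R^s$, with arbitrary mean and possibly singular covariance, and let $Y\sim\pi(Z,\cdot)$. If $g(Z)$ is not almost surely constant, then $\mathbb E[p(Z)\mid Y]$ is non-constant for some polynomial $p$ of degree at most $k$.

For $s=1$ and $Z\sim\mathcal N(0,1)$, the least such degree is the generative exponent of [10]. Singular covariances account for the conditioning that defines the generative leap [9].

### 2.2 Measurements and remainders

For an integer $q$, put $\bar v=(1,v)^{\otimes q}\in\mathbb R^D$, where $D=(d+1)^q$. The order $q$ is always independent of $d$.

**Definition 2.2 (Measurements, forms and remainders).** A *measurement* of size at most $L$ is a map $U(v)=(\bar v^\top A_\alpha\bar v)_\alpha$, where the finitely many matrices $A_\alpha$ are symmetric and $\sum_\alpha A_\alpha^2\preceq L^2I$. A *form* is a measurement with one coordinate. A *remainder* of size at most $L$ is a polynomial $v\mapsto v^\top V(v)\bar v$, where $V$ is a measurement of size at most $L$ with values in $\mathbb R^{d\times D}$.

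A measurement of bounded size takes only polynomially many distinguishable values on the unit ball (Lemma 3.1). A remainder can therefore be large at $v$ only if $v$ correlates with a vector that we are able to guess.

**Lemma 2.1 (Properties of measurements).**

1. Size is subadditive under sums and averages, and raising $q$ does not increase it. For fixed $d,q,L$, the remainders of size at most $L$ form a compact set.
2. Multiplying a measurement or a remainder by a form gives an object of the same kind, and sizes multiply.
3. If $\sum_\alpha A_\alpha A_\alpha^\top\preceq L^2I$ and $\sum_\alpha A_\alpha^\top A_\alpha\preceq L^2I$, then $(\langle v^{\otimes i},A_\alpha v^{\otimes j}\rangle)_\alpha$ is a measurement of size at most $L$.
4. If $U$ is a measurement with values in $(\mathbb R^d)^{\otimes l}$, $l\ge1$, then $\langle U(v),v^{\otimes l}\rangle$ is a remainder of no larger size.
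5. Let $h$ be a random vector with $\mathbb E hh^\top\preceq I$, and $b$ a random form of size at most $L$, with any dependence between them. Then $\mathbb E[b(v)h]$ is a measurement of size at most $L$.

*Proof of Lemma 2.1.* The quantity $\|\sum A_\alpha^2\|^{1/2}$ is the operator norm of the block row $(A_\alpha)$, and each $v^{\otimes i}$ with $i\le q$ is a subvector of $\bar v$. Padding with zeros and symmetrising gives 1, 3 and 4. For 2, use the matrices $A_\alpha\otimes B$, where $B$ is the matrix of the form. For 5, take $A_\alpha=\mathbb E[h_\alpha B]$. Bessel's inequality, applied to each coordinate of $Bz$, gives $\sum_\alpha|A_\alpha z|^2\le\mathbb E|Bz|^2\le L^2|z|^2$. ∎

### 2.3 A Stein identity for subgaussian vectors

We use the following known result. It combines [24, Theorem 1.1] with the softmax martingale coupling of [20, Section 3].

**Lemma 2.2 (Gaussian coupling [24, 20]).** There is a universal constant $C_0$ such that every finitely supported $\sigma$-subgaussian vector $X$ can be coupled with $G\sim\mathcal N(0,C_0^2\sigma^2I)$ as follows. We have $\mathbb E[G\mid X]=X-\mathbb EX$, and each conditional law of $G$ given $X$ has a log-concave density with respect to the law of $G$.

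The conditional laws are controlled by the next lemma, proved in Appendix A.1.

**Lemma 2.3 (Cumulants of uniformly log-concave vectors).** Let $R$ have a log-concave density with respect to $\mathcal N(0,I)$, and write $\log\mathbb Ee^{v^\top R}=\sum_l\kappa_l(v)/l!$, with $\kappa_l$ homogeneous of degree $l$. Then $\operatorname{Cov}(R)\preceq I$. For $l\ge3$, the polynomial $\kappa_l$ is both a form and a remainder of size at most $C_l$. Moreover, $\mathbb E\langle H_l(G),S\rangle^2\le(l!)^2|S|^2$ for $G\sim\mathcal N(0,I)$ and every tensor $S$.

**Theorem 2.1 (Stein identity up to remainders).** Under Assumption 2.1, there is a measurable matrix-valued function $\tau$, with $0\preceq\tau\preceq C_0^2\sigma^2I$, such that for every $j\ge1$ and every bounded measurable $\varphi$,
$$S_{j,\varphi}(v):=\mathbb E\Big[\varphi(X)\Big((v^\top X)^j-(j-1)\,\big(v^\top\tau(X)v\big)\,(v^\top X)^{j-2}\Big)\Big]$$
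is a remainder of size at most $C\|\varphi\|_\infty$. The constant $C$ and the order $q$ depend only on $j$ and $\sigma$.

If the remainders vanished at $v$, then $v^\top X$ would be centred Gaussian given $X$, with variance $v^\top\tau(X)v$. The theorem says that this holds for every subgaussian vector, as far as tests of low complexity can tell.

*Proof of Theorem 2.1.* By homogeneity, assume $C_0\sigma=1$. Let $X'$ be the conditional expectation of $X$ on a finite partition. It is $\sigma$-subgaussian by Jensen's inequality. Couple it with $G$ by Lemma 2.2, with $G$ independent of $X$ given $X'$, and set $R=G-X'$.

Conditionally on $X$, Lemma 2.3 applies to $R$. Let $\kappa_l$ be its conditional cumulants and $\tau'=I-\operatorname{Cov}(R\mid X)$, so that $0\preceq\tau'\preceq I$. The first cumulant is $\kappa_1(v)=-v^\top\mathbb EX$. As $|\mathbb EX|\le\sigma$, it too is both a form and a remainder of bounded size.

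From $\mathbb E[e^{v^\top G}\mid X]=e^{v^\top X'}\mathbb E[e^{v^\top R}\mid X]$ we obtain, for $v$ near zero,
$$e^{v^\top X'}=\mathbb E\big[e^{v^\top G-|v|^2/2}\mid X\big]\exp\Big(\tfrac12v^\top\tau'v-\sum_{l\ne2}\frac{\kappa_l(v)}{l!}\Big).$$
Let $\mu_j$ be the $j$-th moment of $\mathcal N(0,1)$. Comparing the terms of degree $j$ gives
$$(v^\top X')^j=\mu_j(v^\top\tau'v)^{j/2}+\sum_{l\le j,\ l\ne2}b_l(v)\kappa_l(v)+\sum_{l=1}^jb_l'(v)\,\mathbb E\big[\langle H_l(G),v^{\otimes l}\rangle\mid X\big].$$
Here $b_l$ and $b_l'$ are fixed polynomials in $v^\top\tau'v$ and the $\kappa_i(v)$ with $i\neq 2$. They are thus $X$-measurable forms of bounded size.

Multiply by $\varphi(X)b(v)$, where $b(v)$ is $1$ or $v^\top\tau'v$, and take expectations. The first sum becomes a remainder by Lemma 2.1(1, 2). So does the second, by Lemma 2.1(4, 5) with $h=H_l(G)/l!$. Hence, up to remainders of size $C\|\varphi\|_\infty$,
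$$\mathbb E[\varphi\,(v^\top X')^j]\equiv\mu_j\,\mathbb E[\varphi\,(v^\top\tau'v)^{j/2}],$$
$$\mathbb E[\varphi\,(v^\top\tau'v)(v^\top X')^{j-2}]\equiv\mu_{j-2}\,\mathbb E[\varphi\,(v^\top\tau'v)^{j/2}]\qquad(j\ge2).$$
Since $\mu_1=0$ and $\mu_j=(j-1)\mu_{j-2}$, the claim holds with $X'$ and $\tau'$ in place of $X$ and $\tau(X)$, for every bounded $\varphi(X)$.

Finally, refine the partition along a sequence generating the Borel sets. Then $X'\to X$ in every $L^p$, and a subsequence of $\tau'$ converges weak-$*$ in $L^\infty$ to some $\tau(X)$. The coefficients of the polynomials converge, and we conclude by the compactness in Lemma 2.1(1). ∎

## 3 Estimator computation

The estimator maintains a matrix $Q\in\mathbb R^{d\times s}$, which approximates $P$, and a finite partition $\mathcal B$ of $\mathbb R^d$. Its inputs are $s$, $\sigma$, a degree $k\ge0$ and a precision $K\ge2$. It knows neither the design nor the link.

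### 3.1 Regular pairs

Fix a dense sequence $(t_i)$ in the unit sphere of $\mathbb R^s$. Let $(\chi_l)$ enumerate the functions $\cos(\theta y)$ and $\sin(\theta y)$ with $\theta$ rational. Given $(Q,\mathcal B)$, write
$$W=P-Q,\qquad w_i=Wt_i,\qquad m_{i,j}=\mathbb E[(w_i^\top X)^j\mid\mathcal B],\qquad m_{i,-1}=0.$$

**Definition 3.1 (Regular pair).** The pair $(Q,\mathcal B)$ is *$(K,k)$-regular* if $\|W\|_F\le1$ and, for all $1\le i,j,l\le K$ and $1\le j'\le k$,

- **(R1)** $\mathbb E\operatorname{Var}(t_i^\top Q^\top X\mid\mathcal B)\le1/K$;
- **(R2)** $\mathbb E\,|m_{i,j}-(j-1)m_{i,2}m_{i,j-2}|\le1/K$;
- **(R3)** $\mathbb E\,\big|\operatorname{Cov}\big(\chi_l(Y),(t_i^\top P^\top X)^{j'}\mid\mathcal B\big)\big|\le1/K$.

On a typical cell, (R1) says that $Q^\top X$ is almost constant, and (R2) that $W^\top X$ has the moments of a centred Gaussian. Condition (R3), which is void for $k=0$, says that the label carries no signal of degree at most $k$.

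### 3.2 Sampling approximation of a measurement

The next lemma is an algorithmic form of Sudakov's minoration, in the spirit of [4]. We use the matrix Khintchine inequality [23]: for symmetric $N\times N$ matrices and independent standard Gaussian or Rademacher variables $\gamma_\alpha$,
$$\mathbb E\Big\|\sum_\alpha\gamma_\alpha A_\alpha\Big\|\le\sqrt{2\log(2N)}\,\Big\|\sum_\alpha A_\alpha^2\Big\|^{1/2}.\tag{3.1}$$

**Lemma 3.1 (Guessing a measurement).** Given the matrices of a measurement $U$ of size at most $L$, and $\eta>0$, one can sample in polynomial time a vector $\hat u$ with $|\hat u|\le2^qL$ such that, for every $|w|\le1$,
$$\mathbb P(|\hat u-U(w)|\le\eta)\ge d^{-C},\qquad C=C(q,L,\eta).$$

*Proof of Lemma 3.1.* Let $\mathcal U=\{(\operatorname{tr}A_\alpha\rho)_\alpha:\rho\succeq0,\ \operatorname{tr}\rho\le2^q\}$. This convex set contains $u=U(w)$. Its radius is at most $2^qL$, because $(\operatorname{tr}A_\alpha\rho)^2\le\operatorname{tr}\rho\cdot\operatorname{tr}A_\alpha^2\rho$. By (3.1), its Gaussian width is at most $\omega=2^qL\sqrt{2\log(2D)}$.

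Set $t=8\omega/\eta^2$. Draw a standard Gaussian vector $\gamma$, and let $\hat u$ be the projection of $\gamma/t$ onto $\mathcal U$.

Suppose first that $\gamma$ were replaced by $tu+\gamma'$, with $\gamma'$ standard Gaussian. The optimality condition of the projection gives $|\hat u-u|^2\le\langle\gamma',\hat u-u\rangle/t$. Thus $\mathbb E|\hat u-u|^2\le\omega/t$, and $|\hat u-u|\le\eta/2$ with probability at least $1/2$.

The likelihood ratio of the shifted law to the standard one has second moment $e^{t^2|u|^2}\le d^C$. By Cauchy–Schwarz, the same event has probability at least $d^{-C}/4$ without the shift. ∎

### 3.3 A convex class of polynomials

Labels are used through a convex relaxation of $\{x\mapsto(w^\top x)^j:|w|\le1\}$. Write $j=2r+e$ with $e\in\{0,1\}$. From unlabelled data, compute a symmetric matrix $\Gamma_r$ with
$$I\preceq\Gamma_r-\mathbb E[X^{\otimes r}(X^{\otimes r})^\top]\preceq3I.$$
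Set $a(x)=x^{\otimes e}$, $\psi(x)=\Gamma_r^{-1/2}x^{\otimes r}$ and $\omega(x)=\psi(x)\otimes\psi(x)$.

The class $\mathcal F_j$ consists of the functions $f(x)=a(x)^\top M_{12}\,\omega(x)$, where
$$\begin{pmatrix}M_{11}&M_{12}\\M_{12}^\top&M_{22}\end{pmatrix}\succeq0,$$
the block $M_{22}$ is a fully symmetric tensor of order four, and
$$\operatorname{tr}M_{11}\le1,\qquad\operatorname{tr}M_{22}\le C_1,\qquad\hat{\mathbb E}[\omega^\top M_{22}\omega]\le C_1,\qquad\hat{\mathbb E}f^2\le C_1.$$
Here $\hat{\mathbb E}$ is computed from unlabelled data, accurately enough that the last two quantities are within $1$ of their true values whenever the other constraints hold.

For $|w|\le1$, put $\nu=\Gamma_r^{1/2}w^{\otimes r}$, which has bounded norm. The rank-one matrix generated by $(w^{\otimes e},\nu\otimes\nu)$ gives $f(x)=(w^\top x)^j$. It is feasible when $C_1=C_1(j,\sigma)$ is large enough.

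### 3.4 Optimisation procedure

The procedure involves constants $\eta,A,L,\lambda$, fixed in Lemma 4.2, and an order $q\ge K$ for which Theorem 2.1 holds for all $j\le K$. To *split along* a function $f$ is to draw $\theta$ uniformly in $[-A,A]$ and to cut every cell of $\mathcal B$ by the set $\{f>\theta\}$.

One *step* draws $i,j,l\le K$ and, if $k\ge1$, $j'\le k$ uniformly. It also draws two $\mathcal B$-measurable functions uniformly: $\varphi$ with values in $\{-1,1\}$, and $\beta$ with values in $\eta\mathbb Z\cap[-A,A]$. It then performs one of the following moves, chosen uniformly.

**Move 1.** Split along $x\mapsto t_i^\top Q^\top x$.

**Move 2.** Define a polynomial $p$ and a piecewise polynomial map $\Phi:\mathbb R^d\to\mathbb R^D$ by
$$p(v)=\mathbb E[\varphi\,(v^\top X)^j]-(j-1)\mathbb E[\beta\,(v^\top X)^2],$$
$$\langle\bar v,\Phi(x)\rangle=(j-1)\big(\varphi(x)(v^\top x)^{j-2}-\beta(x)\big),$$
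with $\Phi=0$ if $j=1$. Let $\|\cdot\|_{\ell_1}$ be the sum of the absolute coefficients of a polynomial. From unlabelled data, compute $\hat p$ and a symmetric matrix $\Gamma$ with
$$\|\hat p-p\|_{\ell_1}\le\eta,\qquad\eta^2I\preceq\Gamma-\mathbb E[\Phi\Phi^\top]\preceq3\eta^2I.\tag{3.2}$$
Look for measurements $U$ of size at most $2C_0^2\sigma^2$ and $V$ of size at most $L$ such that
$$\big\|\hat p(v)-\langle U(v),\Gamma^{1/2}\bar v\rangle-v^\top V(v)\bar v\big\|_{\ell_1}\le2\eta.\tag{3.3}$$
This is a semidefinite program. If it is infeasible, do nothing. Otherwise apply Lemma 3.1 to $U$ and $V$, obtaining $\hat u$ and $\hat V$. Then toss a fair coin to choose between:

- splitting along $\varphi\,\langle\hat u,\Gamma^{-1/2}\Phi\rangle$;
- replacing $Q$ by $Q+\lambda\hat V\gamma\,t_i^\top$, where $\gamma\sim\mathcal N(0,I_D)$.

**Move 3** (only if $k\ge1$). Put $\xi=\varphi(X)(\chi_l(Y)-\beta(X))$ and $\rho=C\sqrt{d\log d}$. On a labelled batch of size $n$, maximise $\frac1n\sum_m\xi_mf(X_m)\mathbf 1_{|X_m|\le\rho}$ over $f\in\mathcal F_{j'}$. Split along $\varphi f$ for the maximiser $f$.

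Every quantity estimated from unlabelled data is obtained from moments of bounded degree of $X$ on the cells of $\mathcal B$. By Chebyshev's inequality, $d^C$ points give all the accuracies required above, with any prescribed constant probability.

Finally, let $\mathcal H_K$ be a finite $1/K$-net, for the uniform norm, of the $K$-Lipschitz functions on $\mathbb R^s$ that vanish outside the ball of radius $K$.

> **Algorithm 1.**
> 1. Draw $T$ batches. Each has $d^C$ unlabelled points and, if $k\ge1$, $\tilde O(d^{\max(1,k/2)})$ labelled pairs.
> 2. Repeat $d^{C'}$ times, with the same batches: start from $Q=0$ and the trivial partition, and perform $T$ steps, the $t$-th using the $t$-th batch. Record every pair visited.
> 3. On $C''\log d$ new labelled pairs, with labels clipped to $[-K^3,K^3]$, minimise the empirical square loss of $x\mapsto h(Q^\top x)$ over the recorded $Q$ and $h\in\mathcal H_K$.

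The constants $T,C,C',C''$ depend only on $s,\sigma,k,K$. Each partition has at most $2^T$ cells, so the running time is polynomial in $d$.

## 4 Statistical properties

### 4.1 Rademacher complexity

We first bound the number of labels used by Move 3.

**Lemma 4.1 (Uniform convergence over $\mathcal F_j$).** Let $\xi$ be jointly distributed with $X$, with $|\xi|\le2$, and let $\eta,\delta\in(0,1)$. If the constant in $\rho$ is large enough and $n\ge Cd^{\max(1,j/2)}(\log d)^{C_j}$, then with probability at least $1-\delta$,
$$\sup_{f\in\mathcal F_j}\Big|\frac1n\sum_{m=1}^n\xi_mf(X_m)\mathbf 1_{|X_m|\le\rho}-\mathbb E[\xi f(X)]\Big|\le\eta.$$

*Proof of Lemma 4.1.* Jensen's inequality gives $\mathbb E\exp(|X|^2/(\sigma^2d))\le2$. As $\mathbb Ef^2\le C_1+1$, truncation at $\rho$ changes $\mathbb E[\xi f]$ by at most $\eta/2$.

Let $a_m,\psi_m,\omega_m$ be the features of $X_m$, set to zero if $|X_m|>\rho$. By symmetrisation and contraction, it suffices to bound $n^{-1}\mathbb E\sup|\langle M_{12},S\rangle|$, where $S=\sum_m\epsilon_ma_m\omega_m^\top$ and the $\epsilon_m$ are random signs.

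Put $\Psi_m=\psi_m\psi_m^\top$. Positivity of the block matrix and symmetry of $M_{22}$ give
$$\langle M_{12},S\rangle^2\le\langle M_{22},S^\top S\rangle\le\rho^{2e}\sum_m\omega_m^\top M_{22}\omega_m+C_1\Big\|\sum_{i\ne m}\epsilon_i\epsilon_m(a_i^\top a_m)\Psi_i\otimes\Psi_m\Big\|.\tag{4.1}$$
We write $\lesssim$ for inequality up to a constant and a power of $\log(nd)$ depending only on $j$. We use the matrix Chernoff bound [23]: for independent $N\times N$ matrices $0\preceq B_m\preceq bI$,
$$\mathbb E\Big\|\sum B_m\Big\|\le2\Big\|\sum\mathbb EB_m\Big\|+b\log N.$$

For the first term of (4.1), let $J=n\,\mathbb E[\omega\omega^\top]+\rho^{4r}I$. The Chernoff bound gives $\mathbb E\|J^{-1/2}\sum_m\omega_m\omega_m^\top J^{-1/2}\|\lesssim1$, and the constraints give $\langle M_{22},J\rangle\lesssim n+d^{2r}$. The supremum of this term therefore has expectation $\lesssim d^en+d^j$.

For the second term, decoupling [25, Chapter 6] replaces $\epsilon_m$ by an independent copy $\epsilon_m'$, at the cost of a factor $4$. The matrix becomes $\sum_i\epsilon_i\Psi_i\otimes B_i$, where $B_i=\sum_{m\ne i}\epsilon_m'(a_i^\top a_m)\Psi_m$. Apply (3.1) in $\epsilon$, and then in $\epsilon'$ to the block-diagonal matrix with blocks $B_i$. Conditionally on the data, the expected norm is
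$$\lesssim\max_{i\ne m}|a_i^\top a_m|\cdot\Big\|\sum_m\Psi_m^2\Big\|.$$
Subgaussianity gives $\mathbb E\max_{i\ne m}|a_i^\top a_m|\lesssim d^{e/2}$. Since $\mathbb E\psi\psi^\top\preceq I$ and $|\psi_m|\le\rho^r$, the Chernoff bound gives $\mathbb E\|\sum\Psi_m^2\|\lesssim d^r(n+d^r)$.

Set $n_0=d^{\max(1,j/2)}$. Taking square roots in (4.1) and using Cauchy–Schwarz,
$$n^{-1}\mathbb E\sup|\langle M_{12},S\rangle|\lesssim\sqrt{n_0/n}+n_0/n.$$
Markov's inequality concludes the proof. ∎

### 4.2 Gaussian regularity

We measure progress by $\|W\|_F^2$ and by the energy
$$\mathcal E(Q,\mathcal B)=\sum_\zeta\|\mathbb E[\zeta\mid\mathcal B]\|_2^2,$$
where $\zeta$ ranges over $t_i^\top Q^\top X$, $(w_i^\top X)^j$ and $\chi_l(Y)$ for $i,j,l\le K$. When $\|W\|_F\le1$, these variables have bounded fourth moments, and $\mathcal E$ is at most a constant $\mathcal E_{\max}$.

We use the following elementary fact, proved in Appendix A.2. Suppose that
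$$\mathbb Ef(X)^2\le C\qquad\text{and}\qquad\big|\mathbb E\big[f(X)(\zeta-\mathbb E[\zeta\mid\mathcal B])\big]\big|\ge\frac1{4K^2}\tag{4.2}$$
for one of these $\zeta$. If $A$ is large enough, then splitting along $f$ increases $\mathcal E$ by at least $c$ with probability at least $c$. Here $c$ does not depend on $\mathcal B$.

A step is *successful* if it decreases $\|W\|_F^2$ by at least $c$, or if it leaves $Q$ unchanged and increases $\mathcal E$ by at least $c$.

**Lemma 4.2 (Progress).** One can choose $\eta,A,L,\lambda,c$, depending only on $s,\sigma,k,K$, so that the following holds. Let $(Q,\mathcal B)$ have $\|W\|_F\le1$ and at most $B$ cells, and suppose that it is not $(K,k)$-regular. Let $\delta\in(0,1)$. With probability at least $1-\delta$ over the batch, one step is successful with probability at least $d^{-C}$ over its internal randomness. Only $C$ and the constants in the batch sizes depend on $B$ and $\delta$.

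*Proof of Lemma 4.2.* The step picks any prescribed indices, functions $\varphi,\beta$ and move with probability bounded below in terms of $B$ and the parameters. We may therefore choose them. We assume that the unlabelled estimates are accurate. Below, $C$ does not depend on $\eta$, and $\eta$ is taken small enough.

*If (R1) fails,* Move 1 satisfies (4.2) with $f=\zeta=t_i^\top Q^\top X$.

*If (R3) fails,* let $\varphi$ be the sign of the conditional covariance. Choose $|\beta|\le1$ within $\eta$ of $\mathbb E[\chi_l(Y)\mid\mathcal B]$. Then
$$\mathbb E[\xi\,(t_i^\top P^\top X)^{j'}]\ge1/K-C\eta.$$
This polynomial lies in $\mathcal F_{j'}$. By Lemma 4.1, the maximiser $f$ in Move 3 satisfies $\mathbb E[\xi f]\ge1/K-C\eta$, and $\mathbb Ef^2\le C$. Hence $\varphi f$ satisfies (4.2) with $\zeta=\chi_l(Y)$.

*If (R2) fails,* write $w=w_i$ and $m_j=m_{i,j}$. Let $\varphi$ be the sign of $m_j-(j-1)m_2m_{j-2}$. Since $m_{j-2}$ has a bounded fourth moment, for $A=A(\eta)$ large there is an admissible $\beta$ with $\|\beta-\varphi m_{j-2}\|_2\le\eta$. Then $p(w)\ge1/K-C\eta$.

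We check that (3.3) is feasible. By the definition of $S_{j,\varphi}$ in Theorem 2.1,
$$p(v)=\mathbb E\big[(v^\top\tau(X)v)\,\langle\bar v,\Phi(X)\rangle\big]+S_{j,\varphi}(v)-(j-1)S_{2,\beta}(v).$$
The last two terms form a remainder, whose size is less than some $L=L(A)$. The first equals $\langle U_0(v),\Gamma^{1/2}\bar v\rangle$, where
$$U_0(v)=\mathbb E\big[(v^\top\tau(X)v)\,\Gamma^{-1/2}\Phi(X)\big].$$
By (3.2) and Lemma 2.1(5), $U_0$ is a measurement of size at most $C_0^2\sigma^2$. So the program is feasible.

Let $(U,V)$ be any solution. With probability at least $d^{-C(\eta)}$, the guesses $\hat u$ and $\hat V$ are within $\eta$ of $U(w)$ and $V(w)$. We also have $|\Gamma^{1/2}\bar w|^2\le\mathbb E\langle\bar w,\Phi\rangle^2+3\eta^2|\bar w|^2\le C$. Evaluating (3.3) at $w$ gives
$$\langle\hat u,\Gamma^{1/2}\bar w\rangle+w^\top\hat V\bar w\ge1/K-C\eta.$$
One of the two terms is therefore at least $1/(3K)$.

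Suppose that it is the first, which forces $j\ge3$ since otherwise $|\Gamma^{1/2}\bar w|\le C\eta$. Put $f=\langle\hat u,\Gamma^{-1/2}\Phi\rangle$. Then $\mathbb Ef^2\le|\hat u|^2\le C$, and
$$\mathbb E[f\,\langle\bar w,\Phi\rangle]=\langle\hat u,\Gamma^{1/2}\bar w\rangle-\hat u^\top\Gamma^{-1/2}(\Gamma-\mathbb E\Phi\Phi^\top)\bar w\ge\frac1{3K}-C\eta,$$
because $\|\Gamma^{-1/2}\|\le1/\eta$. Moreover, $\langle\bar w,\Phi\rangle$ is within $C\eta$ in $L^2$ of $(j-1)\varphi\,((w^\top X)^{j-2}-m_{j-2})$. Hence $\varphi f$ satisfies (4.2) with $\zeta=(w^\top X)^{j-2}$.

Suppose that it is the second. Then $|\hat V^\top w|\ge c_0:=2^{-q}/(3K)$, while $\|\hat V\|_F\le L':=2^qL$. Put $u=\hat V\gamma$. We have $w^\top u\ge c_0$ with probability at least $0.15$, and $|u|>4L'$ with probability at most $1/16$. So with constant probability,
$$\|W-\lambda ut_i^\top\|_F^2=\|W\|_F^2-2\lambda w^\top u+\lambda^2|u|^2\le\|W\|_F^2-\lambda c_0,$$
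if we take $\lambda=c_0/(4L')^2$. ∎

**Theorem 4.1 (Gaussian regularity of subgaussian vectors).** Under Assumptions 2.1 and 2.2, with probability at least $0.95$, the list recorded by Algorithm 1 contains a $(K,k)$-regular pair. The list has at most $d^C$ entries, each with at most $C$ cells, where $C=C(s,\sigma,k,K)$. For $k=0$, it is computed without labels.

For $k=0$ this is a statement about the design alone. Whatever $P$ is, some pair in the list makes $P^\top X$ nearly Gaussian on most cells, with mean close to $Q^\top X$. The covariance may vary from cell to cell, as it must for Gaussian scale mixtures.

*Proof of Theorem 4.1.* Along successful steps, $Q$ changes at most $1/c$ times. Between two changes there are at most $\mathcal E_{\max}/c$ splits. Take $T>(1+1/c)(1+\mathcal E_{\max}/c)$, so that $T$ consecutive successes from the initial pair are impossible. Apply Lemma 4.2 with $B=2^T$ and $\delta=1/(50T)$.

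Call a run *good at time $t$* if it has already visited a regular pair, or if its first $t$ steps were all successful. Let $p_t$ be the probability of this event given the batches.

The pair reached at time $t-1$ is independent of batch $t$. Among the runs that are good at time $t-1$, consider those for which batch $t$ falls in the exceptional event of Lemma 4.2. Their expected proportion is at most $\delta$. By Markov's inequality, it is at most $1/2$ with probability at least $1-2\delta$, and then $p_t\ge p_{t-1}d^{-C}/2$.

Thus $p_T\ge(d^{-C}/2)^T$ with probability at least $0.96$. A run that is good at time $T$ has visited a regular pair. Polynomially many repetitions contain such a run with probability at least $0.99$. ∎

### 4.3 Statistical convergence

It remains to show that a regular pair yields good features. This is the only place where the exponent $k^*$ is used.

**Lemma 4.3 (Risk of a regular pair).** Suppose that $k^*(\pi)\le k$, or that $|P^\top X|\le R$ almost surely. For every $\varepsilon>0$ there is $K_0$, depending only on $\pi,\sigma,k,\varepsilon$ and, in the second case, $R$, such that every $(K,k)$-regular pair with $K\ge K_0$ satisfies
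$$\mathbb E\big(g(P^\top X)-g(Q^\top X)\big)^2\le\varepsilon.$$

*Proof of Lemma 4.3.* Suppose that there are counterexamples with $K\to\infty$, in varying dimensions and designs. Write $Z=P^\top X$, $M=Q^\top X$ and
$$\Theta=\exp\big((|Z|^2+|M|^2)/(5\sigma^2)\big).$$
Since $\|P\|_F^2+\|Q\|_F^2\le5$, Jensen's inequality gives $\mathbb E\Theta\le2$.

Let $\Delta$ be the sum, over $i,j,l\le K$ with weights $2^{-i-j-l}$, of the $k+2$ non-negative $\mathcal B$-measurable variables whose expectations appear in (R1)–(R3). Then $\mathbb E[K\Delta]\le k+2$. Comparing expectations, we find a cell of positive probability on which
$$\mathbb E[(g(Z)-g(M))^2\mid\mathcal B]\ge\frac\varepsilon2+\frac{\varepsilon}{2(k+4)}\big(\mathbb E[\Theta\mid\mathcal B]+K\Delta\big).\tag{4.3}$$
The left-hand side is at most $C\,\mathbb E[\Theta\mid\mathcal B]^{1/2}$, by the polynomial growth of $g$. On this cell, therefore, $\mathbb E[\Theta\mid\mathcal B]\le C$ and $\Delta\le C/K$.

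Along a subsequence, the laws of $(Z,M)$ on these cells converge weakly. So do the expectations of all continuous functions of polynomial growth. In the limit, (R1) shows that $M$ is a constant $m$. By (R2), each $t_i^\top(Z-m)$ has the moments of a centred Gaussian variable. Hence $Z$ is Gaussian with mean $m$.

In the bounded case, $Z$ is a bounded Gaussian vector, so $Z=m$.

In the other case, note that the cells depend only on $X$, so the law of $Y$ given $Z$ is still $\pi$ on each cell. The functions $z\mapsto\int\chi_l\,d\pi(z,\cdot)$ are bounded and continuous. Thus (R3) gives, in the limit,
$$\operatorname{Cov}\big(\chi_l(Y),(t_i^\top Z)^{j'}\big)=0\qquad\text{for all }i,l\text{ and }j'\le k.$$
Together with the constants, these powers span the polynomials of degree at most $k$. By uniqueness of the Fourier transform, $\mathbb E[p(Z)\mid Y]$ is constant for all such polynomials $p$. Definition 2.1 shows that $g(Z)$ is almost surely constant. This constant is $g(m)$, because $g$ is continuous and $m$ lies in the support of $Z$.

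In both cases the left-hand side of (4.3) tends to zero, a contradiction. ∎

**Theorem 4.2 (Label complexity under every subgaussian design).** Let $\pi$ be a link with $k^*(\pi)\le k<\infty$, and let $\sigma,\varepsilon>0$. For every sufficiently large $K$, there is a constant $C$ such that the following holds for all $d$, all designs satisfying Assumption 2.1 and all $P$ satisfying Assumption 2.2. Algorithm 1 uses at most
$$C\,d^{\max(1,k/2)}(\log d)^{C_k}\ \text{ labels},$$
where $C_k$ depends only on $k$, and at most $d^C$ unlabelled points and operations. With probability at least $0.9$, it returns $\hat Q\in\mathbb R^{d\times s}$ and $\hat h:\mathbb R^s\to\mathbb R$ such that
$$\mathbb E\big(\hat h(\hat Q^\top X)-g(P^\top X)\big)^2\le\varepsilon.$$
If $|P^\top X|\le R$ almost surely, the same conclusion holds for every link with $C\log d$ labels, by running the algorithm with $k=0$. The constants then also depend on $R$.

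The power of $d$ in the number of labels does not depend on the design or on the accuracy. The predictor is itself a multi-index model with $s$ features. If the design can be sampled, no unlabelled data are needed.

*Proof of Theorem 4.2.* By Theorem 4.1 and Lemma 4.3, with probability at least $0.95$ the list contains a matrix $Q$ with $\|Q\|_F\le2$ and $\mathbb E(g(P^\top X)-g(Q^\top X))^2\le\varepsilon/16$.

The tails of $Q^\top X$ are controlled by $\sigma$, and $g$ is continuous with polynomial growth. So for large $K$, some $h\in\mathcal H_K$ satisfies $\mathbb E(h(Q^\top X)-g(Q^\top X))^2\le\varepsilon/16$. This candidate has excess risk at most $\varepsilon/4$.

All candidates are bounded by $K^2$. Clipping $Y$ at $K^3$ therefore changes the difference between the risks of two candidates by $O(\mathbb EY^2/K)$. There are at most $d^C$ candidates. By Hoeffding's inequality, $C''\log d$ labels estimate all their clipped risks within $1/K$, with probability at least $0.95$. The selected candidate has excess risk at most $\varepsilon/4+O(1/K)\le\varepsilon$. ∎

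### 4.4 Dependence on problem parameters

**Choice of the link.** For many common links, the number of labels is nearly linear in $d$.

**Corollary 4.1 (Links of exponent at most two).** Let $Y=g(P^\top X)+N$, where $g$ is continuous with polynomial growth. Let the noise $N$ be independent, centred and square integrable, with a characteristic function that is non-zero on a dense set. Suppose that $g$ is either constant or unbounded on each affine subspace, as is the case for polynomials and convex functions. Then $k^*\le2$, and $\tilde O(d)$ labels suffice under every subgaussian design.

*Proof of Corollary 4.1.* Write a Gaussian input as $Z=m+B\xi$, with $B$ injective and $\xi\sim\mathcal N(0,I_r)$, and suppose that $g(Z)$ is not constant. If $\mathbb E[|\xi|^2-r\mid Y]=0$, then taking Fourier transforms gives $\mathbb E[|\xi|^2-r\mid g(Z)]=0$. But for large $t$, the event $\{|g(Z)|>t\}$ has positive probability and implies $|\xi|^2>r$, a contradiction. ∎

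Damian, Lee and Bruna [9, Section 5] show that noiseless continuous piecewise linear links have generative leap at most two. This class is stable under affine substitutions, and the same Fourier argument handles the noise. Corollary 4.1 therefore also holds for ReLU networks of any fixed size and depth.

**Data distribution.** We now show that the exponent and the hypotheses of Theorem 4.2 cannot be improved, in the usual low-degree sense.

Consider a prior on instances for which $g(P^\top X)$ has a fixed positive variance. Let $\mathbb P_1$ be the resulting law of $n$ labelled pairs, and $\mathbb P_0$ a law under which labels and covariates are independent. An estimator with small enough excess risk distinguishes the two, by validation on a few more pairs. We call the problem *low-degree hard below $d^\gamma$* if
$$|\mathbb E_1F-\mathbb E_0F|\le o(1)\operatorname{Var}_0(F)^{1/2}\tag{4.4}$$
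whenever $n\le d^{\gamma-\Omega(1)}$ and $F$ is a polynomial of degree $d^{o(1)}$ in the covariates, with coefficients depending arbitrarily on the labels. This is evidence of computational hardness, not a lower bound against all algorithms.

**Proposition 4.1 (Sharpness).**

1. Let $2\le k\le k^*(\pi)$ be finite. For some fixed Gaussian design, the problem is low-degree hard below $d^{k/2}$. Moreover, if $g$ is not constant, no estimator reaches a small constant excess risk from $o(d)$ labels under the standard Gaussian design.
2. For every $M\ge2$, there are a polynomial link and subgaussian designs with bounded $P^\top X$ for which, without unlabelled data, the problem is low-degree hard below $d^{M/2}$.
3. For every $M\ge2$, there are a link with $k^*=1$ and a fixed subexponential design for which the problem is low-degree hard below $d^{M/4}$.

The proof, in Appendix A.3, uses the hidden-direction method of [17, 10, 9]. In parts 1 and 3 the design is known, so unlabelled points are of no help. In part 2, Theorem 4.2 shows that they reduce the number of labels to $O(\log d)$.

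## 5 Conclusion

Given unlabelled data, multi-index regression under an arbitrary subgaussian design needs no more labels than under the worst Gaussian design. The reason is that the non-Gaussian behaviour of all the marginals of a subgaussian vector has a description of polynomial size, which a semidefinite program can find.

The result has limits. The accuracy and the number of features are fixed, and the model is well specified. The constant $K_0$ comes from a compactness argument. The exponent of the running time depends on the link and on the accuracy, so Algorithm 1 is not a practical method. Proposition 4.1(2) indicates that some dependence on the link is unavoidable. Whether the dependence on the accuracy can be removed, and whether a penalised estimator such as RegFeaL can be adapted to reach the same number of labels, remain open.

## Appendix A: Additional proofs and results

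### A.1 Proof of Lemma 2.3

By the Brascamp–Lieb inequality [5], $\operatorname{Var}f(R)\le\mathbb E|\nabla f(R)|^2$. In particular, $\operatorname{Cov}(R)\preceq I$. Translation affects neither this inequality nor the cumulants of order at least two, so assume $\mathbb ER=0$. Let $\Lambda(v)=\log\mathbb Ee^{v^\top R}$, and define symmetric tensors $\mathcal A_l$ by
$$e^{v^\top x-\Lambda(v)}=\sum_l\langle\mathcal A_l(x),v^{\otimes l}\rangle/l!.$$
For $l\ge1$ we have $\mathbb E\mathcal A_l(R)=0$. For symmetric $S$ with slices $S_a$, we also have $\partial_a\langle\mathcal A_l,S\rangle=l\langle\mathcal A_{l-1},S_a\rangle$. Induction gives
$$\mathbb E\langle\mathcal A_l(R),S\rangle^2\le(l!)^2|S|^2.$$
This extends to all $S$ by symmetrisation. For Gaussian $R$, it is the claim about $H_l$.

View $\kappa_l$ as a symmetric tensor, and let $S$ be symmetric of order $l\ge1$. Expanding $\nabla\Lambda=\mathbb E[Re^{v^\top R-\Lambda}]$ gives
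$$\kappa_{l+1}[u,S]=\mathbb E[(u^\top R)\langle\mathcal A_l,S\rangle]\le l!\,|u|\,|S|.$$
So the $d\times d^l$ flattening $F_{l+1}$ of $\kappa_{l+1}$ has bounded operator norm. Expanding $\nabla^2\Lambda+\nabla\Lambda\nabla\Lambda^\top=\mathbb E[RR^\top e^{v^\top R-\Lambda}]$ gives, for a matrix $B$,
$$\kappa_{l+2}[B,S]=\mathbb E[(R^\top BR)\langle\mathcal A_l,S\rangle]-\sum_{i=1}^{l-1}\binom li\big\langle B,(F_{i+1}\otimes F_{l-i+1})S\big\rangle.$$
Since $\operatorname{Var}(R^\top BR)\le4\|B\|_F^2$, the $d^2\times d^l$ flattening of $\kappa_{l+2}$ also has bounded operator norm.

Now let $l\ge3$. The first bound shows that $\kappa_l(v)=v^\top F_lv^{\otimes(l-1)}$ is a form of bounded size. Next, write
$$\kappa_l(v)=\sum_av_a\,v^\top A_av^{\otimes(l-2)},$$
where $A_a$ is the $a$-th slice of $\kappa_l$, viewed as a $d\times d^{l-2}$ matrix. The sums $\sum A_aA_a^\top$ and $\sum A_a^\top A_a$ are Gram matrices of the two flattenings, so both are bounded. By Lemma 2.1(3, 4), $\kappa_l$ is a remainder of bounded size. ∎

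### A.2 Proof that (4.2) increases the energy

Let $r=\zeta-\mathbb E[\zeta\mid\mathcal B]$, and let $f_A$ be $f$ clipped to $[-A,A]$. Hölder's inequality gives
$$|\mathbb E[(f-f_A)r]|\le\|f\|_2\|r\|_4\,\mathbb P(|f|>A)^{1/4}\le1/(8K^2)$$
for $A$ large. Since $\mathbb Er=0$,
$$\mathbb E[f_Ar]=\int_{-A}^A\mathbb E[r\mathbf 1_{f>\theta}]\,d\theta.$$
The integrand is bounded by $\|r\|_2\le C$. It therefore exceeds $1/(32AK^2)$ in absolute value for a constant fraction of the thresholds $\theta$.

For such a threshold, let $\mathcal B'$ be the refined partition. The term of $\mathcal E$ associated with $\zeta$ increases by $\|\mathbb E[r\mid\mathcal B']\|_2^2\ge(\mathbb E[r\mathbf 1_{f>\theta}])^2$. No other term decreases. ∎

### A.3 Proof of Proposition 4.1

**A common bound.** Let $(\xi,Y)$ be a random pair, with $\xi\in\mathbb R^r$ either standard Gaussian or bounded. Suppose that, given $Y$, the moments of $\xi$ of degree less than $k$ are those of $\mathcal N(0,I_r)$. Let $U$ be a uniform $d\times r$ matrix with orthonormal columns, and put
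$$X=U\xi+(I-UU^\top)G,$$
with $G$ an independent standard Gaussian vector. Under $\mathbb P_1$, the $n$ pairs share the same $U$. Under $\mathbb P_0$, the covariates are standard Gaussian and independent of the labels. We claim that (4.4) holds for degree $\Delta$ whenever $n=o((d/\Delta)^{k/2})$.

Put $\zeta_j(Y)=\mathbb E[H_j(\xi)\mid Y]/\sqrt{j!}$. It vanishes for $1\le j<k$. We have $\mathbb E|\zeta_j|^2\le C^j$, by orthonormality in the Gaussian case and by Cramér's bound on Hermite polynomials in the bounded case. Also,
$$\mathbb E[H_j(X)\mid Y,U]/\sqrt{j!}=U^{\otimes j}\zeta_j(Y).$$
Expand $F$ in Hermite tensors of the covariates and apply Cauchy–Schwarz. With $U'$ an independent copy of $U$,
$$\frac{|\mathbb E_1F-\mathbb E_0F|^2}{\operatorname{Var}_0F}\le\sum_{(j_1,\dots,j_n)}\mathbb E\big(C\|U^\top U'\|\big)^{j_1+\dots+j_n}.$$
The sum runs over tuples with total in $[1,\Delta]$ whose entries are $0$ or at least $k$. At most $2^ln^{l/k}$ of them have total $l$, and $\mathbb E\|U^\top U'\|^l\le(Cl/d)^{l/2}$. The sum is thus at most $\sum_{l\ge1}(Cn^{1/k}\sqrt{\Delta/d})^l=o(1)$.

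**Part 1.** By Definition 2.1, there is a Gaussian input $Z=m+B\xi$, with $B$ injective, such that $g(Z)$ is not constant and the moment condition above holds. Take the design $\lambda(1,X)$ and $P^\top=\lambda^{-1}(m,BU^\top)$, where $\lambda^2=|m|^2+\|B\|_F^2$. This design is Gaussian and does not depend on $U$, and the common bound applies.

For the linear bound, take $X$ standard Gaussian and $P=U/\sqrt s$, with $r=s$. The posterior of $U$ is invariant under the orthogonal maps that fix the $n$ labelled covariates. The projection of $U$ onto their span has expected squared norm at most $sn/d$. If $n=o(d)$, two independent posterior draws therefore satisfy $\|U^\top U'\|\to0$ in probability. The squared $L^2$ distance between their regression functions then tends to $2\operatorname{Var}g(P^\top X)$. No estimator can be close to both, so none has small excess risk with probability $0.9$.

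**Part 2.** Let $He_M$ be the Hermite polynomial of degree $M$. For $|y|\le y_0$ with $y_0$ small, the equation $He_M=y$ has $M$ simple real roots. The quadrature rule on these roots that integrates polynomials of degree less than $M$ exactly against $\mathcal N(0,1)$ has positive weights. This follows by continuity from Gauss–Hermite quadrature, which is the case $y=0$.

Draw $y$ uniformly in $[-y_0,y_0]$, draw $\xi$ from the corresponding rule, and set $Y=He_M(\xi)+N$ with $N$ independent and standard Gaussian. Then $\xi$ is bounded, $X$ is subgaussian with a constant depending only on $M$, and the common bound applies with $k=M$ and $P=U$.

**Part 3.** Let $d=m^2$, $G\sim\mathcal N(0,I_m)$ and $X=GG^\top-I$, viewed as a vector. Its one-dimensional marginals are uniformly subexponential, by the Hanson–Wright inequality [25]. For a uniform unit vector $u$, take $P=uu^\top$. The feature is $\xi^2-1$, where $\xi=u^\top G$.

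By counting dimensions, there is a non-zero, even, continuous function $h:\mathbb R\to[-1,1]$ that is orthogonal under $\mathcal N(0,1)$ to all polynomials of degree less than $M$. Define the link by
$$Y=b+\min(Z+1,0),\qquad b\in\{-1,1\},\qquad\mathbb E[b\mid Z]=h\big(\sqrt{\max(Z+1,0)}\big).$$
For a non-degenerate Gaussian $Z$ and $t>1$, the event $\{Y\le-t\}$ has positive probability and implies $Z\le-t$. Taking $t$ large shows that $\mathbb E[Z\mid Y]$ is not constant, so $k^*=1$.

Under our design, however, $Y=b$ and $\mathbb E[Y\mid\xi]=h(\xi)$. The pair $(\xi,Y)$ thus satisfies the moment condition with $k=M$. A polynomial of degree $\Delta$ in $X$ has degree at most $2\Delta$ in $G$. The common bound, in dimension $m$, gives hardness below $m^{M/2}=d^{M/4}$. ∎
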